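\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{obs}[thm]{Observation}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}[thm]

\title{A power-saving upper bound on the number of 6-holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Consider a finite planar point set $P$ without three collinear points.
A \emph{$6$-hole in~$P$} consists of six points of $P$ that span a convex hexagon with no point of $P$ in its interior.
We write $h_6(n)$ for the least number of $6$-holes that such a set of $n$ points can have.

The bounds on $h_6(n)$ in the literature are $\Omega(n)$ and $O(n^2)$, and the upper one has been conjectured to give the right order.
We show that this conjecture fails by a power of~$n$, namely that $h_6(n)=O(n^{2-1/46}\log^5 n)$.

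The main ingredient is a projective image of a perturbed grid that looks like a union of concave chains from many prescribed viewpoints, with different chains for different viewpoints.
The proof is elementary and self-contained.
\end{abstract}

%==========================================================================
\section{Introduction}

A finite set in the plane is in \emph{general position} if no line passes through three of its points.
By a theorem of Erd\H{o}s and Szekeres~\cite{ES}, for each $k$, every large enough set $P$ in general position contains the vertices of a convex $k$-gon.
If such a $k$-gon has no point of $P$ in its interior, then its vertex set is called a \emph{$k$-hole in~$P$}.
Erd\H{o}s~\cite{Erdos} asked whether $k$-holes are unavoidable as well.
Harborth~\cite{Harborth} showed that they are for $k=5$, and Horton~\cite{Horton} showed that they are not for $k\ge7$.
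Gerken~\cite{Gerken} and Nicol\'as~\cite{Nicolas07} proved that $6$-holes are unavoidable, and Heule and Scheucher~\cite{HS} found that $30$ points suffice.

Let $h_k(n)$ denote the least number of $k$-holes in an $n$-point set in general position.
B\'ar\'any and F\"uredi~\cite{BF} proved that $h_3(n)$ and $h_4(n)$ have order $n^2$, and they used Horton's sets to show that $h_5(n)$ and $h_6(n)$ are $O(n^2)$.
The constants in the upper bounds were lowered by Valtr~\cite{Valtr95}, by Dumitrescu~\cite{Dumitrescu}, and by B\'ar\'any and Valtr~\cite{BV}, who reached
\[
h_6(n)\le 0.2006\,n^2+o(n^2).
\]

The first superlinear lower bound for $5$-holes, $h_5(n)=\Omega(n\log^{4/5}n)$, is due to Aichholzer et al.~\cite{ABH}, who also discussed the obstacles to extending their method to $6$-holes.
Astudillo-Marb\'an and Sol\'e-Pi~\cite{AS} recently obtained $h_5(n)=\Omega(n^{20/11})$, and Nicol\'as~\cite{Nicolas26} independently obtained $h_5(n)=\Omega(n^{3/2})$.
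For $6$-holes, Valtr~\cite{Valtr12} proved the linear bound $h_6(n)\ge n/229-4$.
It has been conjectured that all four functions $h_3,h_4,h_5,h_6$ grow quadratically; see, for example, the introduction of~\cite{Nicolas26}.

Our main result disproves this conjecture for $6$-holes.
It also rules out the weaker estimate $h_6(n)=n^{2-o(1)}$.

\begin{thm}\label{thm:main}
We have $h_6(n)=O(n^{2-1/46}\log^5 n)$.
In particular, $h_6(n)=O(n^{1.98})$.
\end{thm}

The proof rests on a structural result, for which we need some terminology.
A \emph{viewpoint} is a point or a direction in the plane.
For a viewpoint $o$ and points $q,q'$, we write $\triangle(o,q,q')$ for the triangle with these vertices.
If $o$ is a direction, this means the half-strip swept by the segment $qq'$ as it moves in the direction~$o$.
Two points $q,q'$ of a finite set $Q$ are \emph{$o$-adjacent in~$Q$} if no point of $Q$ lies in the interior of $\triangle(o,q,q')$.
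An \emph{$o$-fan in~$Q$} is a nonempty set of pairwise $o$-adjacent points of~$Q$.
The fans for the upward vertical direction are called \emph{open cups}, and those for the downward one are called \emph{open caps}.
We write $\bar p$ for the vertical projection of a point $p$ to the $x$-axis.

\begin{thm}\label{thm:block}
Let $K\ge2$ be a power of two and let $M=K^{17}$.
There is a set $B$ of $b=\Theta(K^{29})$ points in general position, lying above the $x$-axis and having distinct $x$-coordinates, and there are horizontal translates $B_1,\dots,B_M$ of~$B$, each entirely to the left of the next, with the following properties.
The set $B$ is partitioned into subsets called \emph{rows}, and some of its points are declared \emph{special}; each translate inherits its own rows and special points.
\begin{enumerate}[(i)]
\item\label{B1}
The leftmost point of $B$ is higher than all the others.
The set $B$ has $O(K^{16}b^2)$ $6$-holes and $O(b)$ open cups with at most five points.
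\item\label{B2}
The rows of $B$, each regarded as a separate point set, have altogether at most $b/K$ open cups with three or more points.
\item\label{B3}
Let $i<j$ and $p\in B_i$.
Then $B_j\cup\{\bar p\}$ is in general position.
In $B_j$ there are $O(b)$ $\bar p$-fans with at most five points, and $O(bK^{-1}\log K)$ $\bar p$-fans consisting of special points.
\item\label{B4}
Let $j-i\ge K^{16}$, let $p\in B_i$, and let $q\in B_j$ be a point that is not special.
Then every $\bar p$-fan in $B_j$ that contains $q$ has at most three points.
Moreover, if $p'\in B_1\cup\dots\cup B_{j-1}$ is not in the row of~$p$, then $\triangle(\bar p,\bar p',q)$ has a point of $B_j$ in its interior.
\end{enumerate}
\end{thm}

To use this result, we stretch the translates vertically by very different factors.
Seen from a high translate, all lower ones then appear to lie on the $x$-axis.
By~(\ref{B4}), a $6$-hole that meets several translates must, apart from rare exceptions, take at least three of its points from a single row of a lower translate.
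By~(\ref{B2}), there are few ways to do so.

Several of our tools have a history.
Placing one set high above another and splitting a hole into a cup and a cap goes back to Horton~\cite{Horton}; see also~\cite{BF,Valtr92}.
Perturbed grids were used to control holes by Valtr~\cite{Valtr92} and by B\'ar\'any and Valtr~\cite{BV}.
Convexity in rapidly stretched coordinates was studied systematically by Bukh, Matou\v{s}ek, and Nivasch~\cite{BMN}.
Chains that bulge towards a viewpoint appear in~\cite{AS}, in the form of ``bad assignments'', as an obstacle to lower bounds.

Throughout the paper, logarithms have base~$2$.
The constants hidden in the asymptotic notation are absolute, except that a subscript $K$ allows them to depend on~$K$.

In Section~\ref{sec:main} we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:block}.
Section~\ref{sec:prelim} prepares the proof of Theorem~\ref{thm:block}, and Section~\ref{sec:block} carries it out.
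Section~\ref{sec:final} contains comments on the construction and open problems.

%==========================================================================
\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

The following lemma provides the order in which the translates are stacked.
We use it again in Section~\ref{sec:prelim} to construct the rows.

Let $\prec$ be a linear order on $[m]=\{1,\dots,m\}$, let $I$ be an initial segment of~$\prec$, and let $i\in I$.
We call $j\in I$ a \emph{record for $(i,I)$} if $i\prec j$ and no $z\in I$ strictly between $i$ and $j$ satisfies $j\prec z$.
The word ``between'' always refers to the usual order of the integers, and both $i<j$ and $j<i$ are allowed.

\begin{lem}\label{lem:order}
Let $L\ge2$ be a power of two and let $m\ge1$.
There is a linear order $\prec$ on $[m]$ with the following properties.
\begin{enumerate}[(i)]
\item\label{O1} If $L\nmid i$ and $i<j$, then $i\prec j$.
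\item\label{O2} For every initial segment $I$ and every $i\in I$, there are $O(L+\log m)$ records for $(i,I)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $L\mid j$, let $r(j)$ be the largest power of two dividing~$j$.
Otherwise let $r(j)=0$.
We order $[m]$ by increasing value of $f(j)=j+4r(j)$, breaking ties arbitrarily.
Part~(\ref{O1}) holds because $f(i)=i<j\le f(j)$.

For part~(\ref{O2}), let $f^*$ be the maximum of $f$ on~$I$.
Let $j$ be a record for $(i,I)$ and put $s=\max\{2r(j),L\}$.
We show that
\begin{equation}\label{eq:record}
j\in[i-2s,\,i+2s]\cup[f^*-4s,\,f^*].
\end{equation}
From $f(j)\ge f(i)\ge i$ we get $j\ge i-4r(j)\ge i-2s$.
Suppose that $j>i+2s$.
Since $j\not\equiv s\pmod{2s}$, there is an integer $z\equiv s\pmod{2s}$ with $j-2s<z<j$.
It lies strictly between $i$ and~$j$, it has $r(z)=s$, and so
\[
f(z)=z+4s>j+2s\ge f(j).
\]
As $j$ is a record, we have $z\notin I$ and thus $f(z)\ge f^*$.
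Hence $f^*-4s\le z<j\le f(j)\le f^*$, which proves~\eqref{eq:record}.

By~\eqref{eq:record}, at most $8L+2$ records have $r(j)=0$.
For each positive value~$r$, the records with $r(j)=r$ are multiples of $r$ in two intervals of length~$8r$, so there are at most $18$ of them.
At most $\log m$ positive values occur.
\end{proof}

Fix a power of two $K\ge2$ and take the sets $B_1,\dots,B_M$ from Theorem~\ref{thm:block}.
For odd $j$, let $Q_j=B_j$.
For even $j$, let $Q_j$ consist of a single point of~$B_j$.
Let $\prec$ be the order on $[M]$ given by Lemma~\ref{lem:order} for $L=2$.
By part~(\ref{O1}) of the lemma,
\begin{equation}\label{eq:left}
\text{if $j$ is odd and $i\prec j$, then $i<j$.}
\end{equation}

The \emph{layer} $P_j$ is the image of $Q_j$ under a map $(x,y)\mapsto(x,D_jy)$.
We put $P_{\prec j}=\bigcup_{i\prec j}P_i$.
The factors $D_j>0$ are chosen one by one, in the order~$\prec$, so large that the following two conditions hold.
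\begin{enumerate}[(S1)]
\item Every point of $P_j$ is higher than every point of $P_{\prec j}$.
\item A triple of points of $P_{\prec j}\cup P_j$ with at least one point in $P_j$ keeps its orientation when each of its points $p\in P_{\prec j}$ is replaced by $\bar p$ and each of its points in $P_j$ is replaced by the corresponding point of~$Q_j$.
\end{enumerate}
To see that (S2) can be achieved, divide all $y$-coordinates by $D_j$ and let $D_j\to\infty$.
Then the triple tends to the replaced triple, so it suffices that the latter is not collinear.
This is clear if it has one or three points in~$Q_j$.
If it has two, then $j$ is odd, and we apply \eqref{eq:left} and Theorem~\ref{thm:block}(\ref{B3}).

The set $P=P_1\cup\dots\cup P_M$ is thus in general position, and $|P|=M(b+1)/2=\Theta(K^{46})$.
By the \emph{first} and the \emph{last} layer of a subset of $P$ we mean the first and the last layer, with respect to~$\prec$, that the subset meets.

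\begin{lem}\label{lem:cups}
Let $i\prec j$.
Then $P_{\prec j}$ has $O(b\log^4K)$ open cups with at most five points whose first layer is~$P_i$.
\end{lem}

\begin{proof}
Let $I=\{z\in[M]:z\prec j\}$ and let $S$ be such a cup.
The set $S\cap P_i$ is an open cup in~$P_i$, so by Theorem~\ref{thm:block}(\ref{B1}) it can be chosen in $O(b)$ ways.

Take $p\in S\cap P_i$ and $q\in S\cap P_k$, where $k\ne i$.
No point of $P_{\prec j}$ lies vertically above the segment~$pq$.
If some $z\in I$ strictly between $i$ and $k$ satisfied $k\prec z$, then by (S1) the layer $P_z$ would lie above this segment.
So $k$ is a record for $(i,I)$.
Furthermore, $q$ is the leftmost point of~$P_k$.
This is trivial for even~$k$.
For odd $k$, the point $p$ is to the left of $P_k$ by~\eqref{eq:left}.
If the leftmost point of $P_k$ were different from~$q$, it would be higher than both $p$ and $q$, and it would lie above~$pq$.

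By Lemma~\ref{lem:order}(\ref{O2}), the at most four points of $S\setminus P_i$ therefore belong to a set of $O(\log K)$ points that depends only on $i$ and~$j$.
\end{proof}

We now count the $6$-holes in~$P$.
By Theorem~\ref{thm:block}(\ref{B1}), there are $O(MK^{16}b^2)=O(M^2b^2/K)$ of them that lie in a single layer.

Let $H$ be any other $6$-hole, let $P_j$ be its last layer, and put $H_0=H\cap P_{\prec j}$.
Let $H_1$ be the subset of $Q_j$ that corresponds to $H\cap P_j$.
By (S2), every point $q$ of $P_j$ lies above every line through two points of $P_{\prec j}$.
Hence, for $p,p'\in H_0$, a point of $P_{\prec j}$ above the segment $pp'$ would lie inside $\triangle(p,p',q)$.
It follows that $H_0$ is an open cup in $P_{\prec j}$.
Condition (S2) also shows that $H_1$ is a $\bar p$-fan in $Q_j$ for every $p\in H_0$.

We fix $j$ and distinguish four cases.
By Lemma~\ref{lem:cups}, there are $O(Mb\log^4K)$ choices for $H_0$ altogether.

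\begin{enumerate}
\item
\emph{The index $j$ is even.}
Then $H$ is determined by~$H_0$, which gives $O(Mb\log^4K)$ holes.

\item
\emph{The index $j$ is odd and all points of $H_1$ are special.}
By Theorem~\ref{thm:block}(\ref{B3}), each $H_0$ leaves $O(bK^{-1}\log K)$ choices for~$H_1$.
This gives $O(Mb^2K^{-1}\log^5K)$ holes.

\item
\emph{The index $j$ is odd and $H_0$ meets only layers $P_i$ with $j-K^{16}<i<j$.}
By Lemma~\ref{lem:cups}, there are $O(K^{16}b\log^4K)$ choices for~$H_0$.
By Theorem~\ref{thm:block}(\ref{B3}), each of them leaves $O(b)$ choices for~$H_1$.
This gives $O(Mb^2K^{-1}\log^4K)$ holes.

\item
\emph{None of the above holds.}
Then $j$ is odd, some $q\in H_1$ is not special, and, by~\eqref{eq:left}, some $p\in H_0$ lies in a layer $P_i$ with $j-i\ge K^{16}$.
The first assertion of Theorem~\ref{thm:block}(\ref{B4}) gives $|H_1|\le3$, so $|H_0|\ge3$.
All of $H_0$ lies in the row of~$p$, since otherwise the second assertion and (S2) would produce a point of $P_j$ inside a triangle spanned by~$H$.
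By Theorem~\ref{thm:block}(\ref{B2}), there are at most $Mb/K$ choices for~$H_0$, and again each leaves $O(b)$ choices for~$H_1$.
This gives $O(Mb^2/K)$ holes.
\end{enumerate}

Summing over $j$, we find that $P$ has $O(M^2b^2K^{-1}\log^5K)=O(K^{91}\log^5K)$ $6$-holes.

Finally, given $n$, let $K\ge2$ be the least power of two for which $|P|\ge n$.
Then $K=O(n^{1/46})$.
Every $6$-hole in the set of the $n$ leftmost points of $P$ is a $6$-hole in~$P$.
Hence $h_6(n)=O(n^{91/46}\log^5n)$, and Theorem~\ref{thm:main} follows.

%==========================================================================
\section{Preliminaries for the proof of Theorem~\ref{thm:block}}\label{sec:prelim}

\paragraph*{Orientations}

If $o$ is a direction, given by a vector, we define the orientation of $(q,q',o)$ and of its cyclic shifts to be that of $(q,q',q+o)$.
In particular, $q$ and $q'$ are collinear with $o$ if the line $qq'$ is parallel to~$o$.
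For every viewpoint~$o$, a point $z$ is interior to $\triangle(o,q,q')$ if and only if the triples $(o,q,z)$, $(q,q',z)$, and $(q',o,z)$ are non-collinear and equally oriented.
So fans are determined by orientations.

Let $R$ be a set with distinct $x$-coordinates.
We say that $o$ \emph{looks down on} $R$ if $(q,q',o)$ is counterclockwise whenever $q,q'\in R$ and $q$ is to the left of~$q'$.
If all these triples are clockwise, then $o$ \emph{looks up at}~$R$.
Comparing $o$ with a vertical direction gives the following.

\begin{obs}\label{obs:look}
If $o$ looks down on $R$, then the $o$-fans in $R$ are its open cups.
If $o$ looks up at $R$, then the $o$-fans in $R$ are its open caps.
\end{obs}

\paragraph*{Rows}

The points of a concave chain form no open cup of size three, but they form far too many $6$-holes.
The next lemma removes most of these holes by lowering every $L$th point.

\begin{lem}\label{lem:row}
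Let $L\ge2$ be a power of two, let $x_1<\dots<x_m$, and put $\Lambda=L+\log m$.
There is a set $R$ of points $p_j=(x_j,y_j)$, $j\in[m]$, in general position and with all $|y_j|$ arbitrarily small, that satisfies the following.
\begin{enumerate}[(i)]
\item\label{R1} $R$ has at most $3m$ open cups, and at most $m/L$ of them have three or more points.
\item\label{R2} For $1\le k\le5$, the set $R$ has $O(m\Lambda^{k-1})$ open caps with $k$ points.
\item\label{R3} $R$ has $O(m^2\Lambda^4)$ $6$-holes.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\prec$ be the order from Lemma~\ref{lem:order} and let $\rho(j)$ be the position of $j$ in it.
Put $y_j=-\eta\,\omega^{\rho(j)}$ with $\eta>0$.
If $\omega$ is large enough, then the following holds for all $i<j<k$, whatever $\eta$ is:
the point $p_j$ lies strictly below the segment $p_ip_k$ if $j$ is the $\prec$-last of $i,j,k$, and strictly above it otherwise.
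In particular, $R$ is in general position.
We take $\eta$ as small as required.

For~(\ref{R1}), let $i<j<k$ and $L\nmid j$.
Then $j\prec k$, so $p_j$ lies above $p_ip_k$.
Consequently, all integers strictly between the least and the greatest index of an open cup are multiples of~$L$.
An open cup is therefore a single point, a pair $\{p_j,p_{j+1}\}$, or one of the sets $\{p_{j-1},p_{j+1}\}$ and $\{p_{j-1},p_j,p_{j+1}\}$ with $L\mid j$.

For~(\ref{R2}), let $i$ be the $\prec$-first index of an open cap and let $j$ be another of its indices.
If $z$ is strictly between $i$ and $j$ and $j\prec z$, then $p_z$ lies below $p_ip_j$, which is impossible.
So $j$ is one of the $O(\Lambda)$ records for $(i,[m])$.

For~(\ref{R3}), let $i$ and $k$ be the $\prec$-first and the $\prec$-last index of a $6$-hole, let $j$ be another of its indices, and put $I=\{z:z\prec k\}$.
Suppose that some $z\in I$ strictly between $i$ and $j$ satisfies $j\prec z$.
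Then $p_z$ lies below $p_ip_j$.
The vertical line through $p_z$ also crosses one of the segments $p_ip_k$ and $p_jp_k$, and $p_z$ lies above that segment because $z\prec k$.
So $p_z$ is inside $\triangle(p_i,p_j,p_k)$, a contradiction.
Thus each of the four remaining indices is one of the $O(\Lambda)$ records for $(i,I)$.
\end{proof}

\paragraph*{A projective map}

For $T>0$, we put $o^*=(-T^2,2)$ and
\[
\Phi(x,y)=\left(\frac{2-y}{1+x/T^2},\ \frac{1}{1+x/T^2}\right).
\]
This is a projective bijection from the halfplane $x>-T^2$ onto the halfplane $y>0$, so it preserves segments and convex hulls there.
Let $q$ be a point of its domain.
By substitution, $\Phi$ takes the half-open segment from $q$ to $o^*$ to the upward vertical ray from~$\Phi(q)$.
For $t>0$, it takes the ray from $q$ in the direction $(t,1)$ to the half-open segment from $\Phi(q)$ to $(-T^2/t,0)$.
This gives the following dictionary.

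\begin{obs}\label{obs:Phi}
Let the upward vertical direction correspond to $o^*$, and for $t>0$ let the point $(-T^2/t,0)$ correspond to the direction $(t,1)$.
Let $Q$ be a finite set in the halfplane $x>-T^2$.
For corresponding viewpoints, $\Phi$ identifies the fans in $Q$ with the fans in $\Phi(Q)$, and it identifies the pairs of points collinear with the viewpoint.
For $q\in Q$, it maps the interior of the cone with apex $q$ spanned by two such directions onto the interior of the triangle spanned by $\Phi(q)$ and the two corresponding points.
\end{obs}

%==========================================================================
\section{Proof of Theorem~\ref{thm:block}}\label{sec:block}

We begin with an outline.
The set $B$ is the image under $\Phi$ of a set made of almost horizontal rows at integer heights.
For large~$T$, each row of $B$ is then very close to a vertical line with an integer $x$-coordinate.
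We arrange the translates of $B$ in $K$ groups, with distance $T$ between consecutive groups.
In the coordinates of one translate, the projection of a row of an earlier translate is thus close to a point $(-dT-w,0)$, where $0\le d<K$ and $w$ are integers.
By Observation~\ref{obs:Phi}, this point corresponds to the direction $(t,1)$ with $t=T^2/(dT+w)$.
For $d\ge1$,
\begin{equation}\label{eq:expand}
\frac{T^2}{dT+w}=\frac Td-\frac{w}{d^2}+O_K(1/T).
\end{equation}
The point of~\eqref{eq:expand} is that the denominators stay below $K^2$ although $w$ has a much larger range.
If the rows consist of points with $x$-coordinates $aT+c$ for integers $a$ and~$c$, then relatively few lines in all these directions together suffice to cover the rows in each direction, in the sense that the lines meet the $x$-axis in few places.
One additional row of \emph{guards}, small compared with the whole set, separates these lines for all the directions simultaneously.
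A slight shift of the rows bends each line into a concave chain, and a chain between two guards has no fan with four points (Lemma~\ref{lem:aligned}).

For $d=0$, and also from~$o^*$, the rows are seen one after another, and the number of small fans is linear (Lemmas~\ref{lem:lateral} and~\ref{lem:fans}).
For the $6$-holes inside~$B$, a crude estimate is enough (Lemma~\ref{lem:inner}).

\subsection{The flat model}

We put
\[
U=K^4,\qquad N=3K^{20},\qquad \gamma=\sqrt2-1,\qquad \delta=T^{-1/2},
\]
where $T$ is always assumed to be sufficiently large in terms of~$K$.
The set $A$ is the union of the following horizontal rows, in which $u,a,c,d,k,l$ range over integers.
\begin{itemize}
\item For $U<u\le2U$, a row of \emph{ordinary points}
\[
A_u=\bigl\{(aT+c+\delta\sqrt u,\,-u):\ 0\le a<K^3,\ 0\le c<K^2N\bigr\}.
\]
\item The row of \emph{guards}
\[
A_0=\Bigl\{\Bigl(\frac{kT+l+\gamma}{d},\,0\Bigr):\ 1\le d<K,\ 0\le k\le3U,\ |l|\le \frac{4UN}{d}\Bigr\}.
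\]
\item A row consisting of the single point $(-T,1)$, which we call the \emph{roof}.
\end{itemize}
The guards and the roof are the special points.
There are $UK^5N=3K^{29}$ ordinary points, and
\[
|A_0|\le\sum_{d=1}^{K-1}(3U+1)\Bigl(\frac{8UN}{d}+1\Bigr)=O(K^{28}\log K).
\]
Thus $b=|A|$ satisfies $b=\Theta(K^{29})$ and $|A_0|=O(bK^{-1}\log K)$.
All points other than the roof have $x$-coordinates in $[-4UN,\,4UT]$.

We consider two kinds of viewpoints, and call both \emph{admissible}.
\begin{itemize}
\item Let $d$ and $w$ be integers with $1\le d<K$ and $|w|\le N$.
A direction $(t,1)$ is \emph{aligned of type $(d,w)$} if
\[
t=\frac Td-\frac w{d^2}+e\qquad\text{with }|e|\le T^{-3/4}.
\]
\item The point $o^*$ and the directions $(t,1)$ with $T^2/N\le t\le T^2$ are \emph{lateral}.
\end{itemize}
The set $A$ is not in general position, but the definition of fans applies to it unchanged.

\subsection{Aligned viewpoints}

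\begin{lem}\label{lem:aligned}
Let $o=(t,1)$ be an aligned direction.
\begin{enumerate}[(i)]
\item\label{A1} No two points of $A$ are collinear with~$o$.
\item\label{A2} Every ordinary point belongs to $O(1)$ $o$-fans in~$A$, and each of them has at most three points.
\item\label{A3} Let $o'=(t',1)$ be a lateral direction or an aligned direction of a different type, and let $q$ be an ordinary point.
Then the cone with apex $q$ spanned by $o$ and $o'$ has a guard in its interior.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(d,w)$ be the type of $o$, and let $e$ be as in the definition.
We call $\sigma(x,y)=x-ty$ the \emph{shadow} of the point $(x,y)$, and we identify each guard with its shadow.
For an ordinary point $q=(aT+c+\delta\sqrt u,-u)$, we have $\sigma(q)=s(q)+\psi(u)$, where
\[
s(q)=\frac{kT+z}{d},\qquad k=ad+u,\qquad z=cd-\frac{uw}{d},\qquad \psi(u)=\delta\sqrt u+eu.
\]
Here $k$ is an integer with $0\le k\le3U$, and $z$ is rational with
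\[
|z|\le K^2Nd+\frac{2UN}d\le\frac{3UN}d .
\]
The function $\psi$ vanishes at $0$ and is strictly concave.
It is increasing on $[0,2U]$, since its derivative there is at least $\delta/(2\sqrt{2U})-T^{-3/4}>0$.
Its values on this interval are $O_K(T^{-1/2})$.

\begin{claim}\label{claim:guards}
Let $q$ and $q'$ be ordinary points.
No guard lies in the interval $[s(q),\sigma(q)]$, and on each side of $\sigma(q)$ there is a guard at distance less than~$2$.
If $s(q)\ne s(q')$, then some guard lies strictly between $\sigma(q)$ and $\sigma(q')$.
\end{claim}

The difference between $s(q)$ and a guard has the form $\alpha T+\beta$, where $(\alpha,\beta)$ belongs to a finite set depending only on~$K$.
The number $\beta$ is irrational because $\gamma$ is, so $\beta\ne0$.
For large $T$, all these differences therefore have absolute value $\Omega_K(1)$, and no guard lies in $[s(q),\sigma(q)]$.

The guards $(kT+l+\gamma)/d$ with the present values of $k$ and $d$ form an arithmetic progression with difference $1/d$.
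By the bound on~$|z|$, it extends beyond $s(q)$ in both directions.
So on each side of $s(q)$ there is a guard at distance less than $1/d$, which gives the second assertion.

For the third assertion, it now suffices to show that distinct values $s(q)$ and $s(q')$ differ by at least~$1/d$.
Let $k',z',u'$ be the parameters of~$q'$.
If $k\ne k'$, then the two values are at distance $\Omega_K(T)$.
If $k=k'$, then $u\equiv u'\pmod d$, so $z-z'$ is a nonzero integer.
This proves Claim~\ref{claim:guards}.
\medskip

We apply the shear $(x,y)\mapsto(\sigma(x,y),y)$.
It fixes the guards and makes $o$ vertical, so two points are adjacent exactly if no point lies strictly above the open segment between them.

A \emph{chain} is the set of all ordinary points with a given value $s$ of~$s(q)$.
The points of a chain belong to different rows, and they lie on the curve
\[
\Gamma=\{(s+\psi(u),\,-u):0\le u\le2U\}.
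\]
This curve starts at $(s,0)$ and is the graph of a decreasing, strictly concave function.
By Claim~\ref{claim:guards}, the chain and the point $(s,0)$ lie strictly between two consecutive guards $g<g'$, and no other chain lies between these guards.
The shadow $-T-t$ of the roof is more than $2$ to the left of every guard.
Thus all points of $A$ have different shadows, which is part~(\ref{A1}).

Let $q_1,q_2,\dots$ be the points of the chain from left to right.
We determine the points that can be adjacent to~$q_i$.
\begin{itemize}
\item A segment from $q_i$ to a point of another chain, or to a guard other than $g$ and~$g'$, passes below $g$ or~$g'$.
\item The segment from the roof to $q_i$ descends, and its midpoint lies to the left of $g$ and below the $x$-axis.
So it passes below~$g$.
\item If $|i-j|\ge2$, then the segment $q_iq_j$ passes below the points of the chain between them, by the concavity of~$\Gamma$.
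\item If $i\ge2$, then the segment from $(s,0)$ to $q_i$ passes below~$q_1$, again by concavity.
Since $g$ lies on the $x$-axis to the left of $(s,0)$, the segment $gq_i$ also passes below~$q_1$.
\end{itemize}
A fan that meets the chain is therefore a subset of $\{g,q_1,g'\}$ or of some $\{q_i,q_{i+1},g'\}$.
This is part~(\ref{A2}).

For part~(\ref{A3}), we note that $|t-t'|\ge K^{-2}$.
Indeed, if $o'$ has type $(d,w')$ with $w'\ne w$, then $|t-t'|\ge d^{-2}-2T^{-3/4}$, and in all other cases $|t-t'|=\Omega_K(T)$.
So the cone meets the $x$-axis in an interval of length at least $UK^{-2}\ge4$.
One endpoint of this interval is $\sigma(q)$, and Claim~\ref{claim:guards} yields a guard in its interior.
\end{proof}

\subsection{Lateral viewpoints}

Let $o$ be a lateral viewpoint.
The \emph{end} of a row of $A$ is its leftmost point if $o=o^*$, and its rightmost point if $o$ is a direction.

\begin{lem}\label{lem:lateral}
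Let $o$ be a lateral viewpoint.
\begin{enumerate}[(i)]
\item\label{L1} No two points of $A$ are collinear with~$o$.
\item\label{L2} Let $S$ be an $o$-fan in $A$ that does not consist of ends only, and let $R$ be the lowest row that $S$ meets.
Then $S\setminus R$ is contained in a set of at most three points that depends only on $o$ and~$R$.
\end{enumerate}
\end{lem}

\begin{proof}
We give the argument for a direction~$o$.
For $o=o^*$, which is higher than all rows, exchange left and right and replace the ray from a point in the direction $o$ by the segment from that point to~$o^*$.

The ray from a point $q'\in A$ in the direction $o$ has nonzero slope of absolute value $O_K(T^{-2})$.
The set $A$ has width $O_K(T)$, and the heights of different rows differ by at least~$1$.
So the ray crosses the line of each higher row to the right of all of~$A$.
This gives~(\ref{L1}).

Suppose that $q,q'\in S$ and that $q$ is in a higher row than~$q'$.
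Then all points of the row of $q$ to the right of $q$ are interior to $\triangle(o,q,q')$, so $q$ is an end.
Thus $S\setminus R$ consists of ends, and some $q'\in S\cap R$ is not an end.
Part~(\ref{L2}) is now trivial unless $R=A_u$ is an ordinary row.

In that case, suppose that $S$ contains the end $q$ of an ordinary row $A_v$ with $v\le u-2$.
The ends of the ordinary rows are within distance $O_K(\delta)$ of one vertical line, and $q'$ is at least $1-O_K(\delta)$ to the left of this line.
So the segment $q'q$ crosses the line of $A_{u-1}$ at least $1/2-O_K(\delta)$ to the left of the end of~$A_{u-1}$.
The ray from $q'$ crosses it to the right of this end.
The end of $A_{u-1}$ is then interior to $\triangle(o,q,q')$, a contradiction.
Hence $S\setminus R$ can contain only the roof, the end of~$A_0$, and the end of the row immediately above~$R$.
\end{proof}

\subsection{Bending the rows}

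The admissible viewpoints are $o^*$ and the directions $(t,1)$ with $t$ in a compact set.
By Lemmas~\ref{lem:aligned}(\ref{A1}) and~\ref{lem:lateral}(\ref{L1}), none of them is collinear with two points of~$A$.
Hence there is an $\varepsilon\in(0,1/T)$ such that moving every point of $A$ by at most $\varepsilon$ preserves
\begin{itemize}
\item the left-to-right order within each row,
\item the orientation of every non-collinear triple in~$A$, and
\item the orientation of $(q,q',o)$ for all distinct $q,q'\in A$ and all admissible~$o$.
\end{itemize}

We move the points of each row vertically, by less than $\varepsilon/2$, so that the row becomes a translate of the set given by Lemma~\ref{lem:row} for $L=K$.
We then put the whole set in general position by a further perturbation of size less than $\varepsilon/2$, small enough to preserve all orientations within each row.
Let $A'$ be the resulting set.
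We identify its points with the corresponding points of~$A$.

By the choice of $\varepsilon$, for every admissible~$o$, each $o$-fan in $A'$ is also an $o$-fan in~$A$.
Lemma~\ref{lem:aligned} remains true for~$A'$; for part~(\ref{A3}), note that membership of a guard $g$ in the cone is determined by the orientations of $(q,g,o)$ and $(q,g,o')$.
Moreover, every admissible viewpoint looks down on every row of~$A'$, and every point of $A'$ looks down on the lower rows and up at the higher rows.

\begin{lem}\label{lem:fans}
Let $o$ be admissible.
In $A'$ there are $O(b)$ $o$-fans with at most five points, and $O(bK^{-1}\log K)$ $o$-fans consisting of special points.
\end{lem}

\begin{proof}
By Observation~\ref{obs:look}, the intersection of an $o$-fan with a row is empty or an open cup of that row.
Lemma~\ref{lem:row}(\ref{R1}) thus shows that at most $6|A_0|+1$ fans consist of special points.

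If $o$ is aligned, then there are $O(b)$ other fans by Lemma~\ref{lem:aligned}(\ref{A2}).
Let $o$ be lateral.
There are $U+2$ rows, so at most $(U+2)^5=O(K^{20})$ fans with at most five points consist of ends only.
For any other fan, the part in its lowest row can be chosen in at most $3b$ ways by Lemma~\ref{lem:row}(\ref{R1}), and the rest in at most $8$ ways by Lemma~\ref{lem:lateral}(\ref{L2}).
\end{proof}

\begin{lem}\label{lem:inner}
The set $A'$ has $O(K^{16}b^2)$ $6$-holes.
\end{lem}

\begin{proof}
For every row, the parameter $\Lambda$ in Lemma~\ref{lem:row} is at most $K+\log b=O(K)$.
So $O(K^4b^2)$ $6$-holes lie in a single row.

Let $H$ be a $6$-hole that meets at least two rows.
Let $H^+$ and $H^-$ be its parts in the highest and in the lowest of them, and put $k=|H^+|$.
By Observation~\ref{obs:look}, the set $H^+$ is an open cap of its row and $H^-$ is an open cup of its row.
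By Lemma~\ref{lem:row}, there are $O(bK^{k-1})$ choices for $H^+$ and $O(b)$ choices for~$H^-$.

Fix $p\in H^+$ and $q\in H^-$, and let $r$ be one of the at most $5-k$ remaining points of~$H$.
We return to the flat set~$A$.
By the choice of $\varepsilon$, the triangle $\triangle(p,q,r)$ has no point of $A$ in its interior either.
Let $z$ be the point where the segment $pq$ crosses the line of the row of~$r$.
If $r\ne z$, then the open segment $zr$ lies in the interior of the triangle.
So $r$ is either $z$ or the point of its row nearest to $z$ on one of the two sides.
This leaves $O(U)$ candidates for~$r$.

The number of these holes is therefore at most $\sum_{k=1}^5O(b^2K^{k-1}U^{5-k})=O(b^2U^4)$.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:block}}

We put $B=\Phi(A')$, with the rows and the special points inherited from~$A'$.
The set $B$ is in general position and lies above the $x$-axis.
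Its points have distinct $x$-coordinates, since no two points of $A'$ are collinear with~$o^*$.

The points of $A'$ have $x$-coordinates $O_K(T)$.
So the image of the row at height $y$ lies within distance $O_K(1/T)$ of the vertical line $x=2-y$.
We call the integer $2-y$ the \emph{offset} of the row.
Different rows have different offsets, and all offsets lie in $[1,2U+2]$.

The roof has offset~$1$, so its image is the leftmost point of~$B$.
It has the smallest $x$-coordinate in~$A'$, so its image is also the highest point of~$B$.
By Observation~\ref{obs:Phi}, the open cups in $B$ correspond to the $o^*$-fans in~$A'$.
Lemmas~\ref{lem:fans} and~\ref{lem:inner} now give part~(\ref{B1}).
Similarly, the open cups of a row of $B$ correspond to the $o^*$-fans of a row of~$A'$, which are its open cups by Observation~\ref{obs:look}.
So part~(\ref{B2}) follows from Lemma~\ref{lem:row}(\ref{R1}).

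For $j\in[M]$, write $j-1=k_jK^{16}+r_j$ with integers $0\le k_j<K$ and $0\le r_j<K^{16}$, and put
\[
F_j=k_jT+3Ur_j,\qquad B_j=B+(F_j,0).
\]
Since $2U+2<3U$ and $T$ is large, each $B_j$ lies entirely to the left of~$B_{j+1}$.

Let $i<j$, and let $p$ be a point of $B_i$ in the row with offset~$z$.
Its $x$-coordinate $x_p$ satisfies
\[
F_j-x_p=dT+w+O_K(1/T),\qquad\text{where } d=k_j-k_i \text{ and } w=3U(r_j-r_i)-z.
\]
We have $0\le d<K$, and $|w|<N$ because $N=3UK^{16}$.
For fixed~$j$, different rows of $B_1\cup\dots\cup B_{j-1}$ give different pairs $(d,w)$.
After we translate $B_j$ back to~$B$, the point $\bar p$ corresponds, in the sense of Observation~\ref{obs:Phi}, to the direction
\[
o_p=\Bigl(\frac{T^2}{F_j-x_p},\,1\Bigr).
\]
If $d\ge1$, then $o_p$ is aligned of type $(d,w)$ by~\eqref{eq:expand}.
If $d=0$, then $r_j>r_i$ and so $w\ge U-2$.
In this case $1\le F_j-x_p\le N$, and $o_p$ is lateral.

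In both cases $o_p$ is admissible, so no two points of $A'$ are collinear with it.
Together with Lemma~\ref{lem:fans} and Observation~\ref{obs:Phi}, this gives part~(\ref{B3}).

Finally, suppose that $j-i\ge K^{16}$.
Then $d\ge1$, so $o_p$ is aligned.
If $p'$ lies in another row of $B_1\cup\dots\cup B_{j-1}$, then $o_{p'}$ is lateral or aligned of a different type.
By Observation~\ref{obs:Phi}, parts (\ref{A2}) and~(\ref{A3}) of Lemma~\ref{lem:aligned}, applied to~$A'$, give the two assertions of part~(\ref{B4}).
Theorem~\ref{thm:block} is proved.

%==========================================================================
\section{Final Remarks}\label{sec:final}

\subsection{Comparison with Horton's construction}

In Horton's construction, a set $R$ is placed so high above a set $Q$ that every point of $R$ looks down on $Q$ and every point of $Q$ looks up at~$R$.
Every open cup of $Q$ with three points then forms a $6$-hole with every open cap of $R$ with three points.
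Each point $p$ of $Q$ that is not on the upper hull of $Q$ is the middle point of such a cup: join $p$ to the point on its left that gives the least slope and to the point on its right that gives the greatest slope.
The symmetric statement holds for~$R$.
So there are $\Omega(|Q||R|)$ $6$-holes, unless almost all points of one of the two sets lie on its convex hull.

Our layers satisfy only the first of these two conditions.
A high layer looks down on all lower ones, but distant lower rows see it in different radial orders.
The second assertion of Theorem~\ref{thm:block}(\ref{B4}) expresses this, and it prevents most cups that meet several rows from being completed to holes.

\subsection{Open problems}

We do not expect the exponent $2-1/46$ to be optimal.
Most of the loss comes from Lemma~\ref{lem:inner}.
Its factor $K^{16}$ forces us to put $K^{16}$ translates in each group, which in turn increases the length of the rows by the same factor.
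This accounts for a factor $K^{32}$ in $|P|=\Theta(K^{46})$.
We have not improved the lower bound, and the order of growth of $h_6(n)$ remains to be determined.

Unlike Horton's sets, our sets contain large holes.
Indeed, the $K-1$ points of a row whose indices lie between two consecutive multiples of $K$ form a hole.
We do not know whether a set of $n$ points with no $7$-hole can have $o(n^2)$ $6$-holes.

%==========================================================================
\end{document}
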